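\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[T1]{fontenc}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[lem]{Example}

\newcommand{\Sph}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\tw}{\Sph^3\,\widetilde{\times}\,\Sph^2}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\newcommand{\II}{\mathrm{II}}

\title{Positive Ricci curvature on simply-connected spin$^c$ 5-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Closed simply-connected 5-manifolds were classified by Smale \cite{Smale} and Barden \cite{Barden}. It is therefore reasonable to ask exactly which of them satisfy a given curvature condition.

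For nonnegative sectional curvature four examples are known: $\Sph^5$, $\Sph^3\times\Sph^2$, the nontrivial bundle $\tw$, and the Wu manifold $\SU(3)/\SO(3)$. Positive sectional curvature on $\Sph^3\times\Sph^2$ was recently obtained in \cite{GFL}. Simas \cite{Simas} proved that there is no further nonnegatively curved example with connected non-abelian symmetry. He also showed that such symmetry is topologically very restrictive: the torsion in $H_2$ must be a sum of copies of $\Z_2$.

For positive Ricci curvature no obstruction is known in the simply-connected case, and it is an open problem whether every manifold in the Barden--Smale list admits such a metric. Those with torsion-free homology do \cite{SY,CG}. The difficulty is torsion. The main source of examples with torsion has been Sasakian geometry, starting with Boyer and Galicki \cite{BG}. However, Koll\'ar \cite{Kollar1} proved that a positive Sasakian structure forces the torsion of $H_2$ to be one of
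$$(\Z_m)^2,\quad (\Z_5)^4,\quad (\Z_4)^4,\quad (\Z_3)^4,\quad (\Z_3)^6,\quad (\Z_3)^8,\quad (\Z_2)^{2k}.$$
Reiser and Tripaldi \cite{RT} reached all spin manifolds in the list for the weaker condition of positive Bakry--\'Emery Ricci curvature. We solve the problem for the Ricci curvature itself, for all spin manifolds and more generally for all spin$^c$ manifolds.

\begin{main}\label{A}
Every closed simply-connected spin$^c$ 5-manifold admits a Riemannian metric of positive Ricci curvature. In particular, this holds for every closed simply-connected spin 5-manifold.
\end{main}

Thus $\Z^b\oplus T\oplus T$ is the second homology group of a simply-connected 5-manifold with $\Ric>0$, for every $b\geq0$ and every finite abelian group $T$. To our knowledge this is new already for the rational homology sphere with $H_2=(\Z_7)^4$. The theorem also covers manifolds without any fixed point free circle action, such as the one with $H_2=(\Z_3\oplus\Z_9)^2$, see \cite{Kollar2}.

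Theorem \ref{A} does not cover the manifolds whose class $w_2$ is nonzero on a torsion element of $H_2$, and we make no claim about sectional curvature.

We do not use a global symmetry. Instead we glue two handlebodies along their common boundary, a connected sum of copies of $\Sph^2\times\Sph^2$. The torsion is produced by the gluing map. The main point is that the relevant maps preserve a path component of the space of metrics of positive Ricci curvature.

\begin{main}\label{B}
Let $N$ be the connected sum of $k$ copies of $\Sph^2\times\Sph^2$. There are a metric $g$ on $N$ with $\Ric>0$ and a basis $s_1,\dots,s_k,f_1,\dots,f_k$ of $H_2(N)$ with the following property. For every skew-symmetric integer $k\times k$ matrix $A$ there is a diffeomorphism $F$ of $N$ such that
$$F_*s_i=s_i,\qquad F_*f_i=f_i+\sum_jA_{ij}s_j,$$
and $F^*g$ is joined to $g$ by a path of metrics with $\Ric>0$.
\end{main}

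The paths come from the following construction.
\vspace{0.3cm}

\noindent{\it Main example.} Divide $\Sph^3\times\R$ by a short translation composed with a rotation through an angle $\alpha$ about a great circle. Over each of several balls centered on this circle, insert a copy of the Riemannian Kerr instanton. For $\alpha=0$ the instanton is the Schwarzschild metric, and we recover the type of metric used by Sha and Yang \cite{SY} and Anderson \cite{Anderson}. The angle of the Kerr family never reaches $2\pi$. But it comes so close, compared with the length of the translation, that the remaining gap can be closed with $\Ric\geq0$. At both $\alpha=0$ and $\alpha=2\pi$ the background is a product, so the instantons can leave the great circle and change places. The two ways of exchanging a pair of instantons differ by a diffeomorphism as in Theorem \ref{B}.
\vspace{0.3cm}

Realizing such automorphisms of $H_2$ by moving the circles along which surgery is performed is an idea of Wall \cite{Wall}. Our gluing tools are Perelman's theorem \cite{Perelman}, a version of Burdick's neck construction \cite{Burdick}, and conformal deformations in the manner of Ehrlich \cite{Ehrlich}.

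Section \ref{prelim} contains these tools. In Section \ref{mainex} we construct the main example. Theorem \ref{B} is proved in Section \ref{isot} and Theorem \ref{A} in Section \ref{fill}.

\section{Preliminaries}\label{prelim}

Homology has integer coefficients. We write $\Delta=\tr\Hess$. Second fundamental forms of boundaries are taken so that a Euclidean ball has $\II>0$. We use the following two published results.

\medskip
\noindent{\bf Classification} \cite{Smale,Barden}. {\it A closed simply-connected spin 5-manifold is determined up to diffeomorphism by $H_2$, and this group has the form $\Z^b\oplus\bigoplus_j(\Z_{m_j})^2$. A closed simply-connected spin$^c$ 5-manifold which is not spin is the connected sum of a spin one with $\tw$.}

\medskip
\noindent{\bf Gluing} \cite{Perelman}, see also \cite{BWW}. {\it Let two compact manifolds with $\Ric>0$ be glued by an isometry between boundary components. If the sum of the two second fundamental forms is positive definite, then the union has a smooth metric with $\Ric>0$ which is unchanged outside an arbitrarily small neighborhood of the seam.}

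\medskip
Recall that in dimension $n$
\begin{equation}\label{conf}
\Ric(e^{-2\xi}g)=\Ric(g)+L_g\xi+(n-2)\big(d\xi^2-|d\xi|^2g\big),
\end{equation}
where $L_g\xi=(n-2)\Hess\xi+(\Delta\xi)g$. For a warped product $g+f^2d\psi^2$ the Ricci tensor has no mixed terms, and it equals
\begin{equation}\label{warp}
\Ric(g)-\frac{\Hess f}{f}\ \text{ on the base},\qquad -\frac{\Delta f}{f}\ \text{ on the unit vertical vector}.
\end{equation}

\begin{lem}\label{alg}
Let $P\geq0$ and $Q$ be continuous quadratic forms on a vector bundle over a compact space. If $Q(v)>0$ whenever $v\neq0$ and $P(v)=0$, then $P+tQ+O(t^2)$ is positive definite for all small $t>0$.
\end{lem}
\begin{proof}
On the unit sphere bundle, $Q$ has a positive lower bound on a neighborhood of the zero set of $P$. Outside this neighborhood $P$ has a positive lower bound.
\end{proof}

Call a metric on a compact connected manifold \emph{admissible} if $\Ric\geq0$ everywhere and $\Ric>0$ at some point. Write $g\sim g'$ if $g$ and $g'$ are joined by a $C^\infty$-continuous path of admissible metrics. The diffeomorphisms $F$ with $F^*g\sim g$ form a group, which depends only on the class of $g$.

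\begin{lem}\label{deform}
Let $N$ be closed and connected, of dimension at least three.
\begin{enumerate}[(a)]
\item If $g$ is admissible, then $g\sim g'$ for a metric $g'$ with $\Ric>0$. If an involution preserves $g$, it can be assumed to preserve $g'$.
\item If $g_0\sim g_1$ and both metrics have $\Ric>0$, then they are joined by a path of metrics with $\Ric>0$.
\item Suppose that $H$ has an admissible metric with totally geodesic boundary $(N,g)$, and that $g$ is admissible. Then $H$ has a metric with $\Ric>0$ and $\II>0$ whose boundary metric $g'$ satisfies $\Ric>0$ and $g'\sim g$.
\end{enumerate}
\end{lem}
\begin{proof}
Call a function $\xi$ \emph{good} for an admissible metric $g$ if $L_g\xi$ is positive on all nonzero null vectors of $\Ric(g)$. By \eqref{conf} and Lemma \ref{alg}, the metric $e^{-2t\xi}g$ then has $\Ric>0$ for small $t>0$. The good functions form a convex set, and a good function remains good for nearby admissible metrics.

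Good functions exist. Take a Morse function $h$ and move its critical points, by a diffeomorphism, into the open set $U$ where $\Ric>0$. For $\xi=e^{\Lambda h}$ we have
$$L_g\xi=\Lambda\xi\Big(\Lambda\big((n-2)dh^2+|dh|^2g\big)+L_gh\Big),$$
which is positive definite outside $U$ for large $\Lambda$. This proves (a), after averaging $\xi$ over the involution.

For (b), let $g_s$ be an admissible path. A partition of unity on $[0,1]$ gives a continuous family $\xi_s$ of good functions with $\xi_0=\xi_1=0$. By Lemma \ref{alg}, the path $e^{-2t\xi_s}g_s$ has $\Ric>0$ for one small $t$.

For (c), choose $h$ on $N$ as above. Extend it to a Morse function on $H$ with negative outward derivative, and move the interior critical points into the set where $H$ has $\Ric>0$. For large $\Lambda$, the function $\xi=e^{\Lambda h}$ is good on both $H$ and $N$. The conformal factor $e^{-2t\xi}$ increases in the outward direction, so the boundary becomes strictly convex.
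\end{proof}

Let $N=\partial H$. We say that an admissible metric $g$ on $N$ \emph{bounds} $H$ if $H$ has an admissible metric with totally geodesic boundary $(N,g')$, where $g'\sim g$.

\begin{prop}\label{glue}
Let $g$ be an admissible metric on a closed connected 4-manifold $N$ which bounds $H$ and $H'$. If $F^*g\sim g$, then $H\cup_FH'$ admits a metric with $\Ric>0$.
\end{prop}
\begin{proof}
By Lemma \ref{deform}, $H$ and $H'$ have metrics with $\Ric>0$ and $\II>0$ whose boundary metrics, identified by $F$, are joined by a smooth path $h_\lambda$, $0\le\lambda\le1$, with $\Ric>0$. On $[T,Te^{1/\kappa}]\times N$ consider
$$dt^2+g_t,\qquad g_t=t\,h_{\kappa\log(t/T)}.$$
The slices have shape operator $S=\frac1{2t}(\mathrm{Id}+\kappa\,h_\lambda^{-1}\partial_\lambda h_\lambda)$. For a unit vector $X$ tangent to a slice, the Riccati, Codazzi and Gauss equations give
\begin{align*}
\Ric(\partial_t,\partial_t)&=-\tr S'-\tr S^2=(1+O(\kappa))\,t^{-2},\\
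\Ric(\partial_t,X)&=(\operatorname{div}S-d\tr S)(X)=O(\kappa\,t^{-3/2}),\\
\Ric(X,X)&=\Ric_{g_t}(X,X)+O(t^{-2})\geq c\,t^{-1}-O(t^{-2}).
\end{align*}
Here $c>0$ and the implied constants depend only on the path. Fix $\kappa$ small. Then for all large $T$ this neck has $\Ric>0$ and $0<S\leq 1/t$.

Multiply the metric of $H$ by $T$. Its boundary then has $\II\geq\nu T^{-1/2}$ for a fixed $\nu>0$, while the end $t=T$ of the neck has $\II\geq-1/T$. The other end of the neck is convex, as is the boundary of the suitably rescaled $H'$. For large $T$ the gluing theorem applies at both ends.
\end{proof}

\section{The main example}\label{mainex}

We first show how to insert an asymptotically flat Ricci-flat metric into the product of a round sphere and a line. Let $(x,\tau)$ be coordinates on $\R^d\times\R$ and put $t=|x|$. On the ball $t\leq8$ write the round metric of radius $R$ as
$$\gamma_R=\frac{dt^2}{1-t^2/R^2}+t^2g_{\Sph^{d-1}}.$$

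\begin{lem}\label{plug}
For $d=3,4$ there is $\eta>0$ with the following property. Let $K_{p,\e}$ be Ricci-flat metrics on $\{\frac12\leq t\leq5\}\times\R$, invariant under translations in $\tau$. Assume that they depend smoothly on $\e\in[0,\e_0]$ and on a parameter $p$ in a compact set, and that
$$K_{p,0}=dx^2+d\tau^2,\quad K_{p,\e}(\partial_\tau,\partial_\tau)=1+2\e u_p+O(\e^2),\quad \|u_p+t^{2-d}\|_{C^2}\leq\eta .$$
Then for each sufficiently large $R$ and all small $\e>0$ there are metrics $G_{p,\e}$ on $\{\frac12\leq t\leq8\}\times\R$, smooth in $(p,\e)$, such that:
\begin{enumerate}[(a)]
\item $G_{p,\e}=K_{p,\e}$ for $t\leq1$, and $G_{p,\e}=\gamma_R+c_\e^2d\tau^2$ for $t\geq7$, with a constant $c_\e=1+O(\e)$;
\item $\Ric(G_{p,\e})\geq0$, with strict inequality for $1<t\leq6$;
\item every element of $\mathrm O(d)\times\mathrm{Isom}(\R)$ preserving $K_{p,\e}$ preserves $G_{p,\e}$.
\end{enumerate}
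\end{lem}
\begin{proof}
Fix a smooth convex function $\chi(t)$ with $\chi=0$ for $t\leq1$, $\chi'>0$ for $t>1$, and $\chi'(7)<10^{-3}$. Put $v=-t^{2-d}-\chi$. On $2\leq t\leq7$ we have $v'>0$, and the Euclidean Laplacian of $v$ is $-\chi''-(d-1)\chi'/t<0$.

Fix a smooth function $q(t)$ with $q=0$ for $t\leq2$, $q'>0$ for $t>2$, and $q=t^2$ for $t\geq3$. The metric
$$\gamma=\frac{dt^2}{1-q/R^2}+t^2g_{\Sph^{d-1}}$$
has sectional curvatures $q'/(2tR^2)$ and $q/(t^2R^2)$. So it is flat for $t\leq2$, positively curved for $t>2$, and equal to $\gamma_R$ for $t\geq3$. It tends to $dx^2$ as $R\to\infty$.

Let $b(t)$ be a nonincreasing cutoff function, equal to $1$ for $t\leq4$ and to $0$ for $t\geq5$. Choose $\eta$ small and then $R$ large, so that
\begin{equation}\label{super}
\Delta_\gamma\big(v+b\,(u_p+t^{2-d})\big)<0\qquad\text{for } 2\leq t\leq7.
\end{equation}
Define $\bar v$ by $\bar v=v$ for $t\leq6$ and $\bar v'(t)=b(t-2)\,v'(t)$. It is constant for $t\geq7$. Since $v'>0$ and $b'\leq0$, we have $\Delta_\gamma\bar v\leq0$ for $t\geq6$. Set
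$$G=b\,\big(e^{-2\e\chi}K+\gamma-dx^2\big)+(1-b)\big(\gamma+(1+\e\bar v)^2d\tau^2\big).$$
Properties (a) and (c) are clear. We check (b) in three regions. All estimates are uniform in $p$.

For $1\leq t\leq2$ we have $G=e^{-2\e\chi}K$. Here $\Hess_K\chi\geq\chi'\Hess_Kt$, while $\Hess_Kt\geq-O(\e)$ and $\Delta_Kt=(d-1)/t+O(\e)$. Since $K$ is Ricci-flat, \eqref{conf} gives
$$\Ric(G)\geq\e\chi'\Big(\frac{d-1}{t}-O(\e)\Big)K,$$
which is positive for $t>1$.

For $2\leq t\leq6$ we have $G=\gamma+d\tau^2$ at $\e=0$, so
$$\Ric(G)=\Ric(\gamma)+\e Q+O(\e^2).$$
At $t=2$ the form $Q$ is positive definite by the preceding estimate. For $t>2$ the null space of $\Ric(\gamma)$ is spanned by $\partial_\tau$. This is a Killing field of $G$ with $|\nabla\partial_\tau|=O(\e)$ and
$$|\partial_\tau|^2=1+2\e\big(v+b\,(u_p+t^{2-d})\big)+O(\e^2).$$
Bochner's formula $\Ric(\partial_\tau,\partial_\tau)=|\nabla\partial_\tau|^2-\frac12\Delta|\partial_\tau|^2$ and \eqref{super} show that $Q(\partial_\tau,\partial_\tau)>0$. Lemma \ref{alg} now gives $\Ric(G)>0$ for small $\e$.

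For $t\geq6$ the metric is a warped product over $\gamma_R$, with superharmonic warping function $1+\e\bar v$. By \eqref{warp}, $\Ric(G)\geq0$ for small $\e$.
\end{proof}

\subsection{The Kerr plugs}

We recall the Riemannian Kerr metric, see \cite{GH,AA}. For $\e>0$ and $a\geq0$ put
$$D=r^2-2\e r-a^2,\quad \Sigma=r^2-a^2\cos^2\vartheta,\quad \sigma=\sqrt{\e^2+a^2},\quad r_+=\e+\sigma .$$
The metric
\begin{equation}\label{kerr}
\begin{split}
\Sigma\Big(\frac{dr^2}{D}+d\vartheta^2\Big)&+\frac D\Sigma\big(d\tau+a\sin^2\vartheta\,d\varphi\big)^2\\
&+\frac{\sin^2\vartheta}{\Sigma}\big((r^2-a^2)d\varphi-a\,d\tau\big)^2
\end{split}
\end{equation}
is Ricci-flat on $r>r_+$. After the identifications
$$(\tau,\varphi)\sim(\tau,\varphi+2\pi)\sim\Big(\tau+\beta,\ \varphi+\frac{2\pi a}{\sigma}\Big),\qquad \beta=\frac{4\pi\e r_+}{\sigma},$$
it extends to a smooth complete metric on $\Sph^2\times\R^2$. With $\theta=\tau/\beta\in\R/\Z$, the pair $(\vartheta,\varphi-2\pi a\theta/\sigma)$ gives spherical coordinates on $\Sph^2$, and $(\sqrt{r-r_+},2\pi\theta)$ gives polar coordinates on $\R^2$. Note that $4\pi\e\leq\beta\leq8\pi\e$.

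Introduce Cartesian coordinates
$$x=\big(\sqrt{r^2-a^2}\,\sin\vartheta\cos\varphi,\ \sqrt{r^2-a^2}\,\sin\vartheta\sin\varphi,\ r\cos\vartheta\big).$$
Then $|x\mp ae_3|=r\mp a\cos\vartheta$, and \eqref{kerr} becomes
$$dx^2+d\tau^2-\frac{2\e r}{\Sigma}\big(d\tau+a\sin^2\vartheta\,d\varphi\big)^2+\frac{2\e r\Sigma}{D\,(r^2-a^2)}\,dr^2 .$$
On $|x|\geq\frac12$ this depends smoothly on small $a$ and $\e$, including $\e=0$.

Let $\rho_\alpha$ be the rotation through $\alpha$ about the $x_3$-axis. Denote by $K_{(a,w),\e}$ the pullback of the Kerr metric by the shear $(x,\tau)\mapsto(\rho_{-\e w\tau}x,\tau)$. It is still Ricci-flat, invariant under translations in $\tau$, and Euclidean at $\e=0$. For bounded $w$ the shear changes $|\partial_\tau|^2$ only by $O(\e^2)$, so
$$u_{(a,w)}=-\frac r\Sigma=-\frac12\Big(\frac1{|x-ae_3|}+\frac1{|x+ae_3|}\Big).$$
Fix $a_0>0$ so small that Lemma \ref{plug}, with $d=3$, applies to the parameter set
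$$0\leq a\leq a_0,\qquad 0\leq w\leq \frac1{4a_0^2}.$$
This set does not depend on $\e$.

In the sheared coordinates, the identification which makes the metric smooth is
\begin{equation}\label{ident}
(x,\tau)\sim(\rho_\alpha x,\tau+\beta),\qquad \alpha=\frac{2\pi a}{\sigma}+\e w\beta .
\end{equation}
For $a=a_0$ the equation $\alpha=2\pi$ has the solution
\begin{equation}\label{gap}
w_*=\frac{2\pi}{\e\beta}\Big(1-\frac{a_0}{\sigma}\Big)=\frac{2\pi\e}{\beta\,\sigma(\sigma+a_0)}\leq\frac1{4a_0^2}.
\end{equation}
This inequality is the key point: for every small $\e$, a full turn is reached within our fixed parameter set.

For $s\in[0,1]$ take $(a,w)=(sa_0,sw_*)$, and write $\alpha(s)$ and $\beta(s)$ for the corresponding constants. Then $\alpha(0)=0$ and $\alpha(1)=2\pi$. The metric given by Lemma \ref{plug} descends to the quotient by \eqref{ident}. Filling in the compact part of the Kerr manifold, we obtain an admissible metric on a manifold $P_s$, which we call a \emph{plug}.

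The map $(x,\theta)\mapsto[\rho_{\alpha(s)\theta}x,\beta(s)\theta]$ identifies $\{7\leq|x|\leq8\}\times\Sph^1$ with a collar of $\partial P_s$. By the description of the Kerr coordinates, it extends to a smooth family of diffeomorphisms $\Sph^2\times D^2\to P_s$, where $\theta$ parametrizes $\partial D^2$. We choose these equivariant under the rotations $\rho$, the translations in $\theta$, and the reflection $x_3\mapsto-x_3$. This reflection is an isometry of every plug. For $s=0$ the reflection $\theta\mapsto-\theta$ is an isometry as well.

\begin{example}[Main example]\label{example}
Let $n\geq2$, and let $\Sph^3$ be the round sphere of a radius $R$ which is large in terms of $n$. Fix an oriented great circle $C$, and now write $\rho_\alpha$ for the rotations of $\Sph^3$ about $C$. Let $B_1,\dots,B_n$ be disjoint copies of the ball $(\{t\leq8\},\gamma_R)$, placed in this order along $C$ with their $x_3$-axes along $C$. They differ by translations along $C$, which commute with $\rho_\alpha$. Let $Y$ be the complement of their interiors, and put
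$$N=(Y\times\Sph^1)\ \cup\ \bigsqcup_{i=1}^n(\Sph^2\times D^2)=\partial(Y\times D^2).$$
Since $Y\times D^2$ is a boundary connected sum of $n-1$ copies of $\Sph^2\times D^3$, the manifold $N$ is the connected sum of $n-1$ copies of $\Sph^2\times\Sph^2$.

Fix $\e$ small. On $Y\times\Sph^1$ let $g_s$ be the pullback of $\gamma_R+c_\e^2d\tau^2$ by
$$(x,\theta)\mapsto(\rho_{\alpha(s)\theta}x,\ \beta(s)\theta).$$
On each copy of $\Sph^2\times D^2$ let $g_s$ be the metric of $P_s$. These metrics fit together smoothly and form an admissible path. Hence
\begin{equation}\label{path}
g_0\sim g_1 .
\end{equation}
On $Y\times\Sph^1$, the metric $g_0$ is a Riemannian product, and $g_1$ is the pullback of a Riemannian product by the twist
$$\Gamma(x,\theta)=(\rho_{2\pi\theta}x,\theta).$$
\end{example}

\section{Isotopies and the proof of Theorem B}\label{isot}

Let $\pi$ be a permutation of $\{1,\dots,n\}$. Since $R$ is large, the balls can be moved rigidly in $\Sph^3$, staying disjoint, so that $B_i$ ends at $B_{\pi(i)}$ and the final map $B_i\to B_{\pi(i)}$ is the translation along $C$. Extend this motion to an ambient isotopy $\phi_u$, $0\leq u\leq1$, with $\phi_0=\mathrm{id}$ and with each $\phi_u$ isometric near the balls.

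On $Y\times\Sph^1$ define
$$S_\pi=\phi_1\times\mathrm{id},\qquad S_\pi'=\Gamma^{-1}S_\pi\Gamma .$$
Near the boundary $\phi_1$ commutes with the rotations, so the two maps agree there. Both extend to diffeomorphisms of $N$ by permuting the plugs.

\begin{lem}\label{swap}
We have $S_\pi^*g_0\sim g_0$ and $(S_\pi')^*g_0\sim g_0$.
\end{lem}
\begin{proof}
Consider the product of $\Sph^3$ with a circle of length $c_\e\beta(0)$. The plug $P_0$ can be inserted over any isometrically embedded copy of the model ball. Insert it over each of the balls $\phi_u(B_i)$. Pull the resulting admissible metric back to $N$ by $\phi_u\times\mathrm{id}$, extended by the identity on the plugs. This gives a path from $g_0$ to $S_\pi^*g_0$.

Since $\alpha(1)=2\pi$, the identification \eqref{ident} is a pure translation for $s=1$ too. So the same argument applies to $P_1$, in the product coordinates given by $\Gamma$, and yields $(S_\pi')^*g_1\sim g_1$. Now use \eqref{path}.
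\end{proof}

It remains to compute the action on homology. Let $p_i\in\partial B_i$ be the point where $C$ leaves $B_i$, and let $\Pi=\{p_1,\dots,p_n\}$. The manifold $N$ arises from $Y\times\Sph^1$ by attaching the discs $\{p_i\}\times D^2$ and then 4-cells. Since $Y$ is simply-connected,
\begin{equation}\label{hom}
H_2(N)\cong H_2(Y\times\Sph^1,\Pi\times\Sph^1)\cong H_2(Y)\oplus\widetilde H_0(\Pi).
\end{equation}
The first summand is generated by the classes $s_i=[\partial B_i]$, with the single relation $\sum s_i=0$. In the second, $p_j-p_i$ stands for the sphere formed by $\ell\times\Sph^1$ and two of the discs, where $\ell$ is any path in $Y$ from $p_i$ to $p_j$. We take as basis $s_1,\dots,s_{n-1}$ and $f_i=p_i-p_n$ for $i<n$.

\begin{proof}[Proof of Theorem \ref{B}]
Take $n=k+1$. The maps $S_\pi$ and $\Gamma$ preserve the pair $(Y\times\Sph^1,\Pi\times\Sph^1)$, so both act on the middle group in \eqref{hom}. The first permutes the $s_i$ and the $p_i$ according to $\pi$. The second fixes the $s_i$.

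To find $\Gamma_*(p_j-p_i)$ for $i<j$, choose $\ell$ in a half great sphere bounded by $C$. The projection of $\Gamma(\ell\times\Sph^1)$ to $Y$ is a sphere of revolution enclosing $B_{i+1},\dots,B_j$. With a suitable common orientation of the $s_i$, this gives
$$\Gamma_*y=y+Ty\quad\text{for } y\in\widetilde H_0(\Pi),\qquad\text{where } Tp_i=s_1+\dots+s_i .$$
Hence the diffeomorphism $S_\pi'S_\pi^{-1}$ of $N$ fixes the $s_i$ and maps $y$ to $y+(\pi T\pi^{-1}-T)y$. For the transposition $\pi=(1\,2)$,
$$(\pi T\pi^{-1}-T)p_1=s_2,\qquad(\pi T\pi^{-1}-T)p_2=-s_1,$$
and the other $p_i$ are mapped to zero.

Conjugating by the maps $S_\pi$ replaces $(1,2)$ by any pair of distinct indices. Under composition of such maps the corresponding skew-symmetric matrices add. Thus for every skew-symmetric integer $n\times n$ matrix $A$ we obtain a diffeomorphism $F_A$ with $F_A^*g_0\sim g_0$, by Lemma \ref{swap}, and
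\begin{equation}\label{FA}
(F_A)_*s_i=s_i,\qquad (F_A)_*y=y+Ay,\qquad\text{where } Ap_i=\sum_jA_{ij}s_j .
\end{equation}
If the last row and column of $A$ vanish, this is the action stated in the theorem. Finally, choose $g\sim g_0$ with $\Ric>0$, and apply Lemma \ref{deform}(b) to $g$ and $F_A^*g$.
\end{proof}

\section{Fillings and the proof of Theorem A}\label{fill}

Suppose that $N$ is the double of a manifold with boundary $X$. Let $H(X)$ be the quotient of $X\times[0,\pi]$ obtained by collapsing $\{x\}\times[0,\pi]$ to a point for each $x\in\partial X$. It is a smooth 5-manifold with boundary $N$. It deformation retracts to $X$, and the inclusion of $N$ is homotopic to the folding map $N\to X$.

Let $g$ be a metric on $N$ which is invariant under the reflection of the double, and let $y$ be the distance from $\partial X$. Let $f(y)$ be positive for $y>0$, odd near $0$ with $f'(0)=1$, and constant outside a collar. Then
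\begin{equation}\label{spun}
g+f(y)^2d\psi^2,\qquad \psi\in[0,\pi],
\end{equation}
is a smooth metric on $H(X)$. Its boundary is isometric to $(N,g)$. The boundary is totally geodesic, being the fixed set of $\psi\mapsto-\psi$ when $\psi$ runs over the whole circle.

\begin{lem}\label{double}
An admissible metric on the 4-manifold $N$ which is invariant under the reflection bounds $H(X)$.
\end{lem}
\begin{proof}
By Lemma \ref{deform}(a) we may assume that $\Ric(g)>0$. We first arrange that the planes containing the normal of $\partial X$ have positive curvature.

Let $\xi=b(y)\sqrt{y^2+\delta^2}$, where $b$ is a fixed even cutoff function supported in a collar and equal to $1$ near $y=0$. There is a constant $C_1$, independent of $\delta\in(0,1]$, with $|\xi'|\leq C_1$ and $\xi''\geq-C_1$. By \eqref{conf}, the metrics $e^{-2t\xi}g$ have $\Ric>0$ for $0\leq t\leq t_0$, where $t_0>0$ is independent of $\delta$. For a plane containing the normal at a point of $\partial X$, the curvature of $e^{-2t_0\xi}g$ has the sign of $\sec_g+t_0/\delta$. This is positive for small $\delta$.

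Replace $g$ by this metric and $y$ by the new distance function. Since $\partial X$ is totally geodesic, the Riccati equation gives $\Hess y\leq0$ on a collar $0\leq y\leq y_0$ in $X$. Choose $f$ with $f''<0$ on $(0,y_0)$ and $f$ constant for $y\geq y_0$. Then $\Hess f\leq0$. By \eqref{warp}, the metric \eqref{spun} has $\Ric\geq0$, and $\Ric>0$ for $0<y<y_0$.
\end{proof}

We apply these constructions to two reflections of the main example. The following observation will identify the resulting manifolds.

\begin{lem}\label{top}
Let $N$ be as in Example \ref{example}, written as a double of simply-connected manifolds $X$ and $X'$. Let $L$ and $L'$ be the kernels of the two folding maps on $H_2(N)$. For every diffeomorphism $F$, the manifold $M=H(X)\cup_FH(X')$ is simply-connected and spin, and
$$H_2(M)\cong H_2(N)/(F_*L+L').$$
\end{lem}
\begin{proof}
Van Kampen's theorem gives $\pi_1(M)=1$. The folding maps are retractions, hence onto in homology, and $H_1(N)=0$. The formula for $H_2(M)$ follows from the Mayer--Vietoris sequence. Both pieces are spin, because they retract to codimension zero submanifolds of their spin boundary. Since $H^1(N;\Z_2)=0$, it follows that $w_2(M)=0$.
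\end{proof}

By the classification, every closed simply-connected spin 5-manifold has $H_2\cong\coker A$ for a skew-symmetric integer $k\times k$ matrix $A$ with $k\geq1$. Indeed, take blocks $\left(\begin{smallmatrix}0&m_j\\-m_j&0\end{smallmatrix}\right)$ and a zero block of size $b$, with a single block $m_1=1$ for $\Sph^5$. Denote this manifold by $M_A$. We extend $A$ by zeros when it is used in \eqref{FA}.

\subsection{The spin case}

The metric $g_0$ is invariant under the reflection $\theta\mapsto-\theta$ of $N$. One half $X_0$ of $N$ consists of $Y\times[0,\frac12]$ and $n$ copies of the product of $\Sph^2$ with a half-disc. It is homotopy equivalent to $Y$, so it is simply-connected. Each sphere $p_j-p_i$ folds onto a disc. Hence the kernel of the folding map is
$$L_0=\widetilde H_0(\Pi).$$

Take $n=k+1$. By Lemma \ref{double}, $g_0$ bounds $H(X_0)$. By Proposition \ref{glue}, the manifold $H(X_0)\cup_{F_A}H(X_0)$ has a metric with $\Ric>0$. By Lemma \ref{top} and \eqref{FA}, it is simply-connected and spin, and its second homology is
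$$H_2(Y)\big/\langle Af_1,\dots,Af_k\rangle\cong\coker A .$$
So it is diffeomorphic to $M_A$. This proves Theorem \ref{A} for spin manifolds.

\subsection{The non-spin case}

It remains to treat $M_A\,\#\,(\tw)$. Take $n=2k$ and put $i'=n+1-i$. Place the balls so that the reflection of $\Sph^3$ in a great sphere perpendicular to $C$ exchanges $B_i$ and $B_{i'}$, and so that they have distance greater than $2$ from this sphere. The reflection commutes with $\rho_\alpha$, and the plugs are invariant under $x_3\mapsto-x_3$. We therefore obtain a reflection of $(N,g_1)$. Let $X_1$ be the half containing the first $k$ plugs.

As in \eqref{hom}, $X_1$ is simply-connected and
$$H_2(X_1)=\langle s_1,\dots,s_k\rangle\oplus\widetilde H_0(\{p_1,\dots,p_k\}),$$
now with no relation among the $s_i$. The folding map sends $s_{i'}$ to $-s_i$. It sends the disc $\{p_{i'}\}\times D^2$ to the disc over the point of $\partial B_i$ opposite to $p_i$. This disc slides to $\{p_i\}\times D^2$ inside $\Sph^2\times D^2$. So the kernel of the folding map is
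$$L_1=\langle\, s_i+s_{i'},\ p_i-p_{i'}\ :\ 1\leq i\leq k\,\rangle .$$
Modulo $(F_A)_*L_0$, the class $p_i-p_{i'}$ equals $-Ap_i$. By Lemma \ref{top}, the manifold $H(X_0)\cup_{F_A}H(X_1)$ is simply-connected and spin, with second homology
$$\langle s_1,\dots,s_k\rangle\big/\langle Ap_1,\dots,Ap_k\rangle=\coker A .$$
It is thus again $M_A$.

\medskip
We now perform a surgery in $H(X_1)$. In the coordinates given by $\Gamma$, the metric $g_1$ on $\{y\leq2\}$ is the product of a piece of the round $\Sph^3$ with a circle of length $l=c_\e\beta(1)=O(\e)$. In particular $\Hess y\leq0$ there. In \eqref{spun} choose $f$ concave, equal to $R\sin(y/R)$ for $y\leq1$, and constant for $y\geq2$. By \eqref{warp} this gives $H(X_1)$ a metric with $\Ric\geq0$ and totally geodesic boundary $(N,g_1)$.

On $\{y\leq1\}$ this metric is the product of a piece of the round $\Sph^4$ of radius $R$ with the circle of length $l$. Fix a ball $B$ in the interior of this piece of $\Sph^4$, independently of $\e$.

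Consider the five-dimensional Riemannian Schwarzschild metric
$$\Big(1-\frac{2\e'}{t^2}\Big)d\tau^2+\Big(1-\frac{2\e'}{t^2}\Big)^{-1}dt^2+t^2g_{\Sph^3}.$$
It is Ricci-flat, and it is smooth on $\Sph^3\times\R^2$ when $\tau$ has period $2\pi\sqrt{2\e'}$. Lemma \ref{plug} applies to it with $d=4$ and $u=-t^{-2}$. Choose the radius $R'$ in that lemma so large that, after rescaling lengths by $R/R'$, the model ball fits in $B$.

The circle in the collar of the rescaled plug has length $2\pi c_{\e'}\sqrt{2\e'}\,R/R'$. This depends continuously on $\e'$ and tends to zero with it, so it equals $l$ for some $\e'$, provided $\e$ was chosen small enough. We may therefore insert the plug over $B$.

Call the result $H'$. It is obtained from $H(X_1)$ by surgery on a circle factor, with its product framing. Its metric is admissible and unchanged near the boundary. So $g_1$ bounds $H'$, and by \eqref{path} so does $g_0$. Proposition \ref{glue} gives a metric with $\Ric>0$ on
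$$M=H(X_0)\cup_{F_A}H'.$$

Finally we identify $M$. Surgery on a circle in the simply-connected manifold $M_A$ gives $M_A\,\#\,(\Sph^3\times\Sph^2)$ for the framing induced by a spanning disc, and $M_A\,\#\,(\tw)$ for the other framing. Our framed circle is isotopic to $\{p_1\}\times\Sph^1\subset N$, framed by the inward normal of $H(X_1)$ and the product framing in the coordinates given by $\Gamma$.

In the original coordinates on $Y\times\Sph^1$, the product framing is the one induced by the disc $\{p_1\}\times D^2$. The two framings differ by the loop $\theta\mapsto\rho_{2\pi\theta}$, which generates $\pi_1(\SO(4))$. Hence $M$ is diffeomorphic to $M_A\,\#\,(\tw)$. This completes the proof of Theorem \ref{A}. \qed

\end{document}
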